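\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\frd}{\mathfrak{d}}
\newcommand{\frs}{\mathfrak{s}}
\renewcommand{\d}{\partial}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Arf}{Arf}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Int}{int}

\title{Topologically slice amphichiral knots with large slice genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

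\begin{document}

\begin{abstract}
We prove that the smooth slice genus is unbounded on topologically slice knots of concordance order two. The same holds for the smooth stabilizing number. The proof uses a new slice genus bound, obtained by decorating the cyclic covers of a slice surface exterior with spin structures and applying the $10/8$ theorem.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{slice genus} $g_4(K)$ of a knot $K\subset S^3$ is the least genus of a smooth, connected, oriented surface in $B^4$ with boundary $K$. Allowing locally flat surfaces gives the topological slice genus $g_4^{\mathrm{top}}(K)$. Write $-K$ for the reverse of the mirror of $K$. Then
\[
g_4^{\mathrm{top}}(K)\le g_4(K)=g_4(-K)\quad\text{and}\quad g_4(K\# K')\le g_4(K)+g_4(K').
\]
The knots with $g_4^{\mathrm{top}}=0$ form a subgroup $\cT$ of the smooth concordance group.

A knot $K$ is \emph{strongly negative amphichiral} if some orientation reversing smooth involution of $S^3$ preserves $K$ and reverses its orientation. In this case $K\# K$ is slice. The slice genus of such a knot is hard to bound from below. Every real valued concordance homomorphism vanishes on it. Moreover, it is slice in a rational homology ball by a theorem of Kawauchi \cite{Kawauchi}, so the correction terms of its surgeries give no information either.

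Nevertheless, Miller \cite{Miller} used Casson--Gordon signatures to find strongly negative amphichiral knots with arbitrarily large $g_4^{\mathrm{top}}$. Her method is topological, so it says nothing about $\cT$. In the other direction, Hedden, Kim, and Livingston \cite{HKL} found a subgroup $(\Z/2)^\infty\subset \cT$ using $d$-invariants of double branched covers; see also \cite{Chen}. Their obstruction requires the double cover of $B^4$ branched along the surface to be a rational homology ball, so it only yields $g_4\ge 1$. These two results leave open the following:

\begin{question}\label{qn:main}
Is the slice genus unbounded on topologically slice knots of finite order in the smooth concordance group?
\end{question}

We are not aware of any earlier example of such a knot with $g_4\ge 2$. The purpose of this paper is to answer Question~\ref{qn:main}.

\subsection{Amphichiral knots}

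If $X$ is a closed 4-manifold, we write $X^\circ$ for $X\setminus \Int B^4$. A properly embedded surface in $X^\circ$ is \emph{null-homologous} if it is trivial in $H_2(X^\circ,S^3)$. Our main result is the following:

\begin{thm}\label{thm:main}
For each integer $b\ge 0$, there is a topologically slice, strongly negative amphichiral knot $K$ with the following property. If $X$ is a smooth, closed, simply connected, spin 4-manifold, and $F\subset X^\circ$ is a smooth, connected, oriented, null-homologous surface with boundary $K$, then
\[
2g(F)+b_2(X)>b.
\]
In particular, $g_4(K)>b/2$, while $g_4^{\mathrm{top}}(K)=0$ and $g_4(K\# K)=0$.
\end{thm}

The \emph{stabilizing number} of a knot with Arf invariant zero is the least $m$ such that the knot bounds a null-homologous disk in $(\#^m S^2\times S^2)^\circ$; see \cite{ConwayNagel}. Its topological version vanishes on $\cT$.

\begin{cor}\label{cor:main}\
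\begin{enumerate}
\item There is a subgroup $(\Z/2)^\infty\subset \cT$ which, for each $g$, contains only finitely many classes with $g_4\le g$.
\item The smooth stabilizing number is unbounded on the elements of order two in $\cT$.
\end{enumerate}
\end{cor}

\subsection{The invariants $D^\pm(K,\chi)$}

Let $\bF$ be the field with two elements, and let $A(K)$ be the Alexander module of $K$ over $\bF[t,t^{-1}]$. This is a finite dimensional vector space, whose dual we denote by $A(K)^*$. To each $\chi\in A(K)^*$, we associate two invariants $D^+(K,\chi)$ and $D^-(K,\chi)$, which are interchanged by mirroring. The character $\chi$ selects spin structures on the cyclic covers of the $0$-surgery of $K$, and the invariants measure by how much, per sheet, spin fillings of these covers can violate the $10/8$ inequality.

\begin{thm}\label{thm:bound}
Let $K$ be a knot with $\Arf(K)=0$, and suppose that $A(K)$ is annihilated by a non-zero polynomial of degree $d$. Let $X$ and $F$ be as in Theorem~\ref{thm:main}, and put $\beta=2g(F)+b_2(X)$. Then there is a subspace $Q\subset A(K)^*$ such that
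\begin{enumerate}
\item $\dim Q\ge \frac12\left(\dim A(K)-d\beta\right)$, and
\item $\max\{D^+(K,\chi),D^-(K,\chi)\}\le \frac98\beta$ for every $\chi\in Q$.
\end{enumerate}
\end{thm}

An amphichiral symmetry of $K$ permutes the characters and interchanges $D^+$ with $D^-$. This does not force the individual invariants to be small. We will construct knots for which $D^+$ or $D^-$ is large at every character outside of a subspace of dimension $\frac14\dim A(K)$.

\subsection{Relation with earlier work}

Our strategy has some resemblance to the work of Juh\'asz and Zemke \cite{JZ}. They keep a slice surface fixed, vary a decoration on it, and study how a symmetry permutes the decorations. In this way, they show that the involutive correction terms, which record the conjugation symmetry of Floer homology, bound the slice genus even though they are not additive. They also exploit the fact that a non-additive bound can be large for $K$ and $-K$ simultaneously, which is what one needs when $K=-K$.

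We work in the cyclic covers of the surface exterior, with spin structures in place of dividing sets. Since $b_2^+$ of these covers is large, we cannot apply the Heegaard Floer results of \cite{JZ}. Instead, conjugation symmetry enters through Furuta's $10/8$ theorem \cite{Furuta}.

Several ingredients are borrowed. The defect of a spin 3-manifold in Section~\ref{sec:background} is, up to normalization, the invariant of Bohr and Lee \cite{BohrLee}; compare \cite{Manolescu}. Donald and Vafaee \cite{DonaldVafaee} applied the $10/8$ theorem to $0$-surgeries to obstruct sliceness, and observed that this can detect topologically slice knots. Konno, Miyazawa, and Taniguchi \cite{KMT} separated the smooth and topological stabilizing numbers using a $10/8$ inequality for involutions. Counting the characters that extend over a surface exterior goes back to Gilmer \cite{Gilmer}. Symmetric satellites with companions $J$ and $-J$ are used in \cite{HKL} and \cite{Miller}.

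\section{Background on the $10/8$ theorem}\label{sec:background}

From now on, manifolds are smooth and oriented, and they are compact unless they are infinite covers. They may be disconnected. Betti numbers are taken over $\Q$.

\subsection{The defect of a 4-manifold}

For a 4-manifold $X$, possibly with boundary, define
\[
\frd(X):=-\frac{\sigma(X)}{8}-b_2^+(X).
\]
Clearly,
\begin{equation}\label{eq:crude}
\frd(X)\ge -\tfrac98\, b_2(X).
\end{equation}

Furuta \cite{Furuta} proved that a closed, connected, spin 4-manifold with indefinite intersection form satisfies $b_2\ge \frac{10}{8}|\sigma|+2$. By Donaldson's theorem \cite{Donaldson}, one with definite intersection form has $b_2=0$. Neither theorem restricts the fundamental group. Together, they give the following:

\begin{thm}\label{thm:108}
If $X$ is a closed spin 4-manifold, then $\frd(X)\le 0$.
\end{thm}

\begin{lem}\label{lem:gluing}
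Suppose that $X$ is obtained from $X'$ by identifying two disjoint closed submanifolds $Y$ and $-Y$ of $\d X'$. Then $\frd(X)\ge \frd(X')-b_1(Y)$.
\end{lem}

\begin{proof}
By Novikov additivity, $\sigma(X)=\sigma(X')$. The sequence
\[
H_2(X';\Q)\to H_2(X;\Q)\to H_1(Y;\Q)
\]
is exact. Hence, a positive definite subspace of $H_2(X;\Q)$ has a subspace of codimension at most $b_1(Y)$ which lifts to $H_2(X';\Q)$. Therefore $b_2^+(X)\le b_2^+(X')+b_1(Y)$.
\end{proof}

\subsection{The defect of a spin 3-manifold}

If $Y$ is a closed 3-manifold with a chosen spin structure, set
\[
\frd(Y):=\sup\{\frd(X): X \text{ is a spin 4-manifold with spin boundary } Y\}.
\]

\begin{lem}\label{lem:properties}
The number $\frd(Y)$ is finite, and satisfies the following:
\begin{enumerate}
\item\label{p:dual} $\frd(Y)+\frd(-Y)\le b_1(Y)$.
\item\label{p:union} $\frd(Y\sqcup Y')\ge \frd(Y)+\frd(Y')$ and $\frd(Y\sqcup -Y)\ge 0$.
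\item\label{p:cob} If $Z$ is a spin cobordism from $Y_0$ to $Y_1$, then
\[
\frd(Y_1)\ge \frd(Y_0)+\frd(Z)-b_1(Y_0).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Spin fillings exist since $\Omega_3^{\mathrm{spin}}=0$. Gluing a filling of $Y$ to a filling of $-Y$, and applying Theorem~\ref{thm:108} and Lemma~\ref{lem:gluing}, we obtain finiteness and \eqref{p:dual}. For \eqref{p:union}, use the disjoint union of two fillings, and the filling $Y\times [0,1]$, whose intersection form vanishes. Claim~\eqref{p:cob} follows from Lemma~\ref{lem:gluing}.
\end{proof}

Suppose that $X$ is simply connected, with connected boundary $Y$. Taking the Poincar\'e dual of the relative second Stiefel--Whitney class identifies the spin structures on $Y$ with the \emph{characteristic classes} of $X$. These are the elements $w\in H_2(X;\bF)$ with $w\cdot x=x\cdot x$ for all $x\in H_2(X;\bF)$. The next lemma is a standard construction; see \cite{Kaplan}.

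\begin{lem}\label{lem:sphere}
Suppose that $S\subset \Int X$ is an embedded sphere with $S\cdot S=m>0$, which represents the characteristic class of a spin structure $\frs$ on $Y$. Then
\[
\frd(Y,\frs)\ge \frd(X)+\frac m8.
\]
\end{lem}

\begin{proof}
Blow up $m-1$ points of $S$. The proper transform is a sphere of square $+1$, which still represents the characteristic class of $\frs$. Blowing it down gives a spin filling of $(Y,\frs)$ with signature $\sigma(X)-m$ and with $b_2^+$ equal to $b_2^+(X)-1$.
\end{proof}

\section{Alexander polynomial one knots with large defect}\label{sec:seeds}

For a knot $J$, write $E_J$ for its exterior and $M_J$ for its $0$-surgery. The manifold $M_J$ has two spin structures. We call the one which extends over the trace of the surgery \emph{even}, and the other one \emph{odd}. On $E_J$, the even spin structure agrees with the spin structure of $S^3$. Since the intersection form of the trace vanishes,
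\begin{equation}\label{eq:even}
\frd(\pm M_J,\frs_{\mathrm{even}})\ge 0.
\end{equation}
We define
\[
\frd(J):=\frd(M_J,\frs_{\mathrm{odd}}),
\]
so that $\frd(-J)=\frd(-M_J,\frs_{\mathrm{odd}})$. In this section, we prove the following:

\begin{prop}\label{prop:seeds}
The invariant $\frd(J)$ is not bounded above on knots with Alexander polynomial one.
\end{prop}

We first show that smoothing a double point has bounded cost.

\begin{lem}\label{lem:crossing}
There is a constant $c_0$ such that $\frd(J')\ge \frd(J)-c_0$ whenever the knots $J$ and $J'$ differ by a crossing change.
\end{lem}

\begin{proof}
The crossing change gives an immersed annulus in $S^3\times [0,1]$ with one double point. Smoothing it, we obtain a genus one cobordism $F$ from $J$ to $J'$. Its exterior $Z$ has $H_1(Z)\cong \Z$, generated by a meridian, and $b_2(Z)=2$. Also,
\[
\d Z=-E_J\cup (F\times S^1)\cup E_{J'},
\]
where $\d F\times \{1\}$ consists of the two Seifert longitudes. Twist the spin structure that $Z$ inherits from $S^3\times[0,1]$ by the non-zero element of $H^1(Z;\bF)$. The result agrees with the odd spin structures on $E_J$ and $E_{J'}$, so it extends over the two surgery solid tori. The union of these solid tori with $F\times S^1$ is therefore a spin 3-torus.

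Fix, once and for all, a spin filling of $T^3$ for each of its eight spin structures. Attach the appropriate filling $Z_0$ to $Z$ along $F\times S^1$. This gives a spin cobordism from $(M_J,\frs_{\mathrm{odd}})$ to $(M_{J'},\frs_{\mathrm{odd}})$, whose second Betti number is at most
\[
b_2(Z)+b_2(Z_0)+b_1(F\times S^1)=b_2(Z_0)+6.
\]
Now apply~\eqref{eq:crude} and Lemma~\ref{lem:properties}\eqref{p:cob}.
\end{proof}

A \emph{null-homologous twist} on a knot is $\pm 1$-surgery along an unknot which has linking number zero with it. We use the following theorem of Ince \cite{Ince}, which builds on work of Borodzik and Friedl \cite{BorodzikFriedl}: if a knot can be turned into a knot with Alexander polynomial one by $m$ null-homologous twists, then this can also be done by $m$ crossing changes.

\begin{proof}[Proof of Proposition~\ref{prop:seeds}]
Fix $k\ge 1$, and let $T$ be the torus knot $T_{2,4k+1}$. Its fiber surface is a linear plumbing of $4k$ Hopf bands. Plumb one more unknotted annulus, with $j$ full twists, to the end of this chain. The boundary of the new surface is a two-bridge link $L=P\cup \eta$ with two components. In particular, $P$ and $\eta$ are unknots. Cutting the new band recovers the fiber surface, so $T$ is a band sum of $P$ and $\eta$. The two sides of the new band lie on different components of $L$, so changing $j$ by one changes the linking number of $L$ by one. We choose $j$ so that the linking number is zero.

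Let $J_k$ be the image of $P$ after $(-1)$-surgery on $\eta$. Let $X_0$ be obtained from $B^4$ by attaching 2-handles along $P$ and $\eta$, with framings $0$ and $-1$, and write $p,e\in H_2(X_0)$ for the corresponding classes. Then $X_0$ is a blow-up of the $0$-trace of $J_k$, with exceptional class $e$. Hence $\d X_0=M_{J_k}$, and the even spin structure has characteristic class $e$. The other characteristic class, $p+e$, therefore belongs to the odd spin structure.

Next, we recall a standard disk for $T$ in $(S^2\times S^2)^\circ$; compare \cite{Yasuhara}. Let $c$ be the axis of the 2-braid $T$, and let $c'$ be a small meridian of $c$. Surgery on the Hopf link $c\cup c'$, with framings $0$ and $\pm 2k$, is equivalent to $\mp 1/(2k)$-surgery on $c$. For a suitable choice of sign, this unknots $T$. Hence, $T$ bounds a disk in $(S^2\times S^2)^\circ$ whose class $\xi$ pairs with the two handle classes as $(\pm 2,0)$. Inverting the linking matrix, we see that
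\[
\xi\equiv 0\pmod 2\quad\text{and}\quad \xi\cdot \xi=\pm 8k.
\]

The knot $T$ also bounds the disk formed by the cores of the two handles of $X_0$ and the band. Together, the two disks give an embedded sphere $S$ in $X=X_0\#(S^2\times S^2)$, with
\[
[S]\equiv p+e\pmod 2\quad\text{and}\quad S\cdot S=-1\pm 8k.
\]
Apply Lemma~\ref{lem:sphere} to whichever of $X$ and $-X$ makes $S\cdot S$ positive. Since $b_2(X)=4$, equation~\eqref{eq:crude} gives
\[
\max\{\frd(J_k),\frd(-J_k)\}\ge \frac{8k-1}{8}-\frac92>k-5.
\]

Both $J_k$ and $-J_k$ can be unknotted by one null-homologous twist. By Ince's theorem, each is at most one crossing change away from a knot with Alexander polynomial one. By Lemma~\ref{lem:crossing}, taking $c_0\ge 0$, one of these knots has $\frd>k-5-c_0$.
\end{proof}

\section{The invariants $D^\pm(K,\chi)$}\label{sec:invariants}

\subsection{Spin structures on cyclic covers}\label{subsec:types}

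Let $\Lambda=\bF[t,t^{-1}]$. Suppose that $N$ is a connected manifold which admits a spin structure, and that we are given an isomorphism $H_1(N)\cong \Z$. Write $N_n$ for the $n$-fold cyclic cover and $N_\infty$ for the infinite cyclic cover, and set
\[
A(N):=H_1(N_\infty;\bF).
\]
By the Wang sequence, $t-1$ is surjective on $H_1(N_\infty)$ with any field coefficients, so this group is finite dimensional; see \cite{Milnor}. Consequently, $t$ has finite order on $A(N)$, and
\begin{equation}\label{eq:b1}
b_1(N_n)\le 1+b_1(N_\infty)<\infty\quad\text{for all } n.
\end{equation}

The two spin structures on $N$ have the same pull-back $\frs_\infty$ to $N_\infty$. We say that a spin structure on $N_n$ has \emph{type}
\[
\chi\in A(N)^*=H^1(N_\infty;\bF)
\]
if its pull-back to $N_\infty$ is $\frs_\infty+\chi$. If $t^n=1$ on $A(N)$, then the Wang sequence reads
\[
0\to H^1(S^1;\bF)\to H^1(N_n;\bF)\to A(N)^*\to 0.
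\]
In this case, $N_n$ has exactly two spin structures of each type. Suppose, in addition, that $Y$ is a component of $\d N$ such that $H_1(Y)\to H_1(N)$ is an isomorphism, and that $t^n=1$ on $A(Y)$. Then the two spin structures of type $\chi$ on $N_n$ restrict to the two spin structures on $Y_n$ whose type is the pull-back of $\chi$ to $A(Y)$.

\subsection{The definition}

For a knot $K$, we have $A(M_K)=A(K)$. We write $M_{K,n}$ for the $n$-fold cyclic cover of $M_K$. If $Y$ is a spin 3-manifold, we write $2Y$ for $Y\sqcup Y$.

\begin{define}
For $\chi\in A(K)^*$, let
\[
D^\pm(K,\chi):=\limsup_{n=m!\to \infty}\ \frac{1}{2n}\max_{\frs}\frd\big(\pm 2(M_{K,n},\frs)\big),
\]
where the maximum is over the two spin structures of type $\chi$.
\end{define}

We use factorials so that $n$ is eventually divisible by any given integer. The reason for taking two copies is the proof of the next lemma.

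\begin{lem}\label{lem:finite}
For all $K$ and $\chi$, we have $D^\pm(K,\chi)>-\infty$.
\end{lem}

\begin{proof}
Choose $p$ such that $t^p=1$ on $A(K)$, and a spin structure $\frs$ of type $\chi$ on $M_{K,p}$. Equip $M_{K,p}$ with a map to $S^1$ classifying the cover $M_{K,\infty}$. Since
\[
\Omega_3^{\mathrm{spin}}(S^1)\cong \Omega_3^{\mathrm{spin}}\oplus \Omega_2^{\mathrm{spin}}\cong \Z/2,
\]
the manifold $2(M_{K,p},\frs)$ bounds a spin 4-manifold $Z$ over $S^1$. If $p$ divides $n$, then the $(n/p)$-fold cyclic cover of $Z$ is a spin filling of two copies of $M_{K,n}$, both with the same spin structure of type $\chi$. Its second Betti number is at most $n/p$ times the number of 2-cells of $Z$. The claim follows from~\eqref{eq:crude}.
\end{proof}

\subsection{Satellites}

Let $R$ be a knot. Suppose that $\alpha_1,\alpha_1',\dots,\alpha_\ell,\alpha_\ell'$ are null-homologous curves in $E_R$ which form an unlink in $S^3$. Given knots $J_1,\dots,J_\ell$, replace a tubular neighborhood of $\alpha_i$ by $E_{J_i}$, and a tubular neighborhood of $\alpha'_i$ by $-E_{J_i}$, interchanging meridians and Seifert longitudes. The resulting manifold is $S^3$, and $R$ becomes a satellite knot $K$.

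The curves lift to the infinite cyclic cover of $M_R$. There, the construction replaces solid tori by homology solid tori. This gives a canonical isomorphism $A(K)\cong A(R)$ of $\Lambda$-modules. Let $a_i,a_i'\in A(R)$ be the classes of lifts of $\alpha_i$ and $\alpha_i'$. For $\chi\in A(R)^*$ and $a\in A(R)$, define
\[
\rho(\chi,a):=\frac1p\,\#\{0\le k<p:\chi(t^ka)=1\},
\]
where $p$ is any positive integer such that $t^p=1$ on $A(R)$.

\begin{prop}\label{prop:satellite}
Let $\chi\in A(R)^*$, and put $\delta_i=\rho(\chi,a_i)-\rho(\chi,a_i')$. Then
\[
D^\pm(K,\chi)\ge D^\pm(R,\chi)-2\ell+\sum_{i\,:\,\delta_i\neq 0}|\delta_i|\cdot \frd\big(\pm\sgn(\delta_i)J_i\big).
\]
\end{prop}

\begin{proof}
We use the standard cobordism $C$ from $M_R\sqcup\bigsqcup_i (M_{J_i}\sqcup -M_{J_i})$ to $M_K$; see \cite{CHL}. It is obtained from the product of the incoming boundary with $[0,1]$ by identifying, at level $1$, the tubular neighborhoods of $\alpha_i$ and $\alpha_i'$ with the surgery solid tori of $M_{J_i}$ and $-M_{J_i}$. By the Mayer--Vietoris sequence, the inclusions of $M_R$ and $M_K$ into $C$ induce isomorphisms on $H_1$ and on $A$, and these give the identification $A(K)\cong A(R)$ above.

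The Seifert longitude of $\alpha_i$ bounds a disk in $S^3\setminus \alpha_i$, and it is identified with the meridian of $J_i$, which bounds a disk in $S^3\setminus \Int E_{J_i}$. The same holds for $\alpha'_i$. Hence, the even spin structures on $M_R$ and the $\pm M_{J_i}$ agree on the solid tori, and they define a spin structure on $C$.

Take $n$ such that $t^n=1$ on $A(R)$. The cover $C_n$ is a cobordism from $M_{R,n}\sqcup Y$ to $M_{K,n}$, where $Y$ consists of $n$ copies of each of the manifolds $M_{J_i}$ and $-M_{J_i}$. The first homology of each solid torus injects into that of the corresponding component of $Y$. Hence $H_2(C_n)$ is generated by classes from the boundary, and $\frd(\pm C_n)=0$.

Each spin structure of type $\chi$ on $M_{R,n}$ extends over $C_n$, and the extension restricts to a spin structure of type $\chi$ on $M_{K,n}$. Consider the copy of $M_{J_i}$ attached along the $k$th lift of $\alpha_i$. It lifts to $C_\infty$, where its meridian represents $t^ka_i$. Its spin structure is therefore odd exactly when $\chi(t^ka_i)=1$. Thus $Y$ contains $n\rho(\chi,a_i)$ odd copies of $M_{J_i}$, and similarly $n\rho(\chi,a'_i)$ odd copies of $-M_{J_i}$.

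Pair off as many odd copies of $M_{J_i}$ and $-M_{J_i}$ as possible. This leaves $n|\delta_i|$ odd copies of $\sgn(\delta_i)M_{J_i}$. By~\eqref{eq:even} and Lemma~\ref{lem:properties}\eqref{p:union},
\[
\frd(\pm Y)\ge n\sum_{i\,:\,\delta_i\ne 0} |\delta_i|\cdot \frd\big(\pm \sgn(\delta_i)J_i\big).
\]
Since $b_1(Y)=2\ell n$, applying Lemma~\ref{lem:properties} to two copies of $\pm C_n$ gives
\[
\frd(\pm 2M_{K,n})\ge \frd(\pm 2M_{R,n})+2\frd(\pm Y)-2b_1(M_{R,n})-4\ell n.
\]
Maximize over the two spin structures, divide by $2n$, and use~\eqref{eq:b1}.
\end{proof}

\section{Slice genus bounds}\label{sec:bounds}

In this section, we prove Theorem~\ref{thm:bound}. Throughout, $K$, $X$, $F$, $d$, and $\beta$ are as in its statement. We denote the Euler characteristic by $e$. We begin by capping off the exterior of $F$, as in \cite{Cha}, while keeping track of spin structures.

\begin{lem}\label{lem:V}
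There is a connected spin 4-manifold $V$ with $\d V=M_K$, such that $H_1(M_K)\to H_1(V)$ is an isomorphism and $e(V)=\beta$.
\end{lem}

\begin{proof}
Let $Z$ be the exterior of $F$ in $X^\circ$. It is spin, and
\[
e(Z)=e(X^\circ)-e(F)=\beta.
\]
Since $F$ is null-homologous, $H_1(Z)\cong \Z$, generated by a meridian. Write $\d Z=E_K\cup (F\times S^1)$, using the trivialization for which $H_1(F\times\{1\})\to H_1(Z)$ vanishes. There is a map $Z\to S^1$ which is the projection on $F\times S^1$, and which has a regular fiber bounded by the union of $F$ and a Seifert surface of $K$. This fiber is a spin 3-manifold. Hence, the spin structure on $F\times \{1\}$ has the same Arf invariant as the one on the Seifert surface, namely $\Arf(K)=0$.

It follows that the spin surface $F\cup D^2$ bounds a spin handlebody $H$. Set
\[
V=Z\cup_{F\times S^1}(H\times S^1).
\]
The spin structure of $Z$ extends over $V$, and we have $\d V=M_K$ and $e(V)=\beta$. Since $H_1(F)\to H_1(H)$ is onto, the Mayer--Vietoris sequence gives $H_1(V)\cong H_1(Z)$.
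\end{proof}

\begin{lem}\label{lem:rank}
The map $i_*\colon A(K)\to A(V)$ induced by inclusion has rank at least $\frac12(\dim A(K)-d\beta)$ over $\bF$.
\end{lem}

\begin{proof}
The $\Lambda$-modules $H_*(M_K;\Lambda)$, $H_0(V;\Lambda)$, and $H_1(V;\Lambda)$ are torsion. By duality, $H_j(V;\bF(t))=0$ for $j\ne 2$. Hence $H_2(V,M_K;\Lambda)$ has rank $e(V)=\beta$. Since $\Lambda$ is a principal ideal domain,
\[
H_2(V,M_K;\Lambda)\cong \Lambda^\beta\oplus T,
\]
where $T$ is torsion. The kernel of $i_*$ is the image of the boundary map
\[
\d\colon \Lambda^\beta\oplus T\to A(K).
\]
Cyclic submodules of $A(K)$ have dimension at most $d$, so $\dim \d(\Lambda^\beta)\le d\beta$.

Up to the involution $t\mapsto t^{-1}$, Poincar\'e duality identifies $\d$ with the restriction map $H^2(V;\Lambda)\to H^2(M_K;\Lambda)$. By the universal coefficient theorem, this identifies $\d|_T$ with
\[
\Ext^1_\Lambda(i_*,\Lambda)\colon \Ext^1_\Lambda(A(V),\Lambda)\to \Ext^1_\Lambda(A(K),\Lambda).
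\]
On finite $\Lambda$-modules, the functor $\Ext^1_\Lambda(-,\Lambda)$ is exact and preserves dimension. Therefore $\dim \d(T)=\operatorname{rank} i_*$. We conclude that
\[
\dim A(K)-\operatorname{rank} i_*=\dim\ker i_*\le d\beta+\operatorname{rank} i_*.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:bound}}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
Let $Q$ be the image of $A(V)^*\to A(K)^*$. The first claim is Lemma~\ref{lem:rank}.

For the second claim, let $\chi\in Q$. If $n=m!$ is large, then $t^n=1$ on both $A(V)$ and $A(K)$. By Section~\ref{subsec:types}, both spin structures $\frs$ of type $\chi$ on $M_{K,n}$ extend over $V_n$. Since $V_n$ and its boundary are connected, we have $b_3(V_n)=b_1(V_n,\d V_n)\le b_1(V_n)$. As $e(V_n)=n\beta$, equation~\eqref{eq:b1} gives
\[
b_2(V_n)=e(V_n)-1+b_1(V_n)+b_3(V_n)\le n\beta+O(1).
\]
Two copies of $\mp V_n$ form a spin filling of $\mp 2(M_{K,n},\frs)$. By Lemma~\ref{lem:properties}\eqref{p:dual}, together with~\eqref{eq:crude} and~\eqref{eq:b1},
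\[
\frd\big(\pm 2(M_{K,n},\frs)\big)\le 2b_1(M_{K,n})+2\cdot\tfrac98\, b_2(V_n)\le 2n\cdot \tfrac98\beta+O(1).
\]
Dividing by $2n$ completes the proof.
\end{proof}

\section{Examples}\label{sec:examples}

We now construct the knots of Theorem~\ref{thm:main}. Fix $b\ge 0$, and put $r=b+1$.

\subsection{A symmetric slice knot}

Let $q=t^2+t+1\in \Lambda$. The trefoil has Alexander module $\Lambda/(q)$. Its $(2,1)$-cable therefore has Alexander module $\Lambda/(q(t^2))=\Lambda/(q^2)$; see \cite{LivingstonMelvin}. Let $R_0$ be the connected sum of $r$ copies of this cable.

View $S^3$ as $\R^3\cup\{\infty\}$, with the orientation reversing involution $\tau(x)=-x$. Tie $R_0$ into the upper half of the $z$-axis, within the upper half-space, and let $R$ be the union of this arc and its image under $\tau$. Then $R=R_0\# -R_0$ is slice, and $\tau$ preserves $R$ and reverses its orientation. We have
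\[
A:=A(R)=A_+\oplus A_-,\qquad A_\pm\cong \big(\Lambda/(q^2)\big)^r,
\]
where the summands come from the two half-spaces. Thus $\dim A=8r$. Also, $t^6=1$ on $A$, because $t^6-1=(t+1)^2q^2$.

We choose $E_R$ to be $\tau$-invariant. The involution acts freely on $E_R$, and it rotates the meridian centered at the origin by $\pi$. Hence it lifts to the infinite cyclic cover of $E_R$, and its lifts commute with $t$. Let $s$ be the lift which translates the preimage of this meridian by half of a period. The deck transformations $s^2$ and $t$ agree at a point, so
\[
s^2=t.
\]
The induced automorphism of $A$, also denoted $s$, interchanges $A_+$ and $A_-$. Define
\[
B:=\{\chi\in A^*:\chi\circ s^3=\chi\}.
\]

\begin{lem}\label{lem:characters}
The subspace $B$ satisfies the following:
\begin{enumerate}
\item $\dim B=2r$.
\item If $\chi\in A^*\setminus B$, then there is an $a\in A$ such that $|\rho(\chi,a)-\rho(\chi,sa)|\ge \frac16$.
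\end{enumerate}
\end{lem}

\begin{proof}
The dimension of $B$ equals that of the kernel of $s^3-1$ on $A$. Since $s^3$ interchanges $A_+$ and $A_-$, and has square $t^3$, this kernel is
\[
\{x+s^3x: x\in A_+,\ t^3x=x\}.
\]
The kernel of $t^3-1=(t+1)q$ on $\Lambda/(q^2)$ is $q\Lambda/(q^2)$, which has dimension two. This proves the first claim.

For the second claim, note that $\rho$ takes values in $\frac16\Z$. It therefore suffices to show that if $\rho(\chi,a)=\rho(\chi,sa)$ for all $a$, then $\chi\in B$. This hypothesis says that
\[
\sum_{k=0}^5(-1)^{\chi(t^ka)}=\sum_{k=0}^5(-1)^{\chi(t^ksa)}\quad\text{for all }a\in A.
\]
Distinct complex characters of a finite abelian group are linearly independent, so $\chi\circ s=\chi\circ t^k$ for some $k$. Hence $\chi$ is fixed by $s^{2k-1}$. It is also fixed by $s^{12}=1$. Since $\gcd(2k-1,12)$ divides $3$, it is fixed by $s^3$.
\end{proof}

\begin{rem}
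If we had used the trefoil in place of its cable, then $B$ would have half the dimension of $A^*$, and Theorem~\ref{thm:bound} would allow $Q\subset B$.
\end{rem}

\subsection{Symmetric satellites}

List the elements of $A$ as $a_1,\dots,a_\ell$.

\begin{lem}\label{lem:curves}
There are null-homologous curves $\alpha_1,\dots,\alpha_\ell$ in $E_R$ such that some lift of $\alpha_i$ to the infinite cyclic cover represents $a_i$, and such that
\[
\alpha_1\cup\tau\alpha_1\cup\dots\cup\alpha_\ell\cup\tau\alpha_\ell
\]
is an unlink in $S^3$ with $2\ell$ components.
\end{lem}

\begin{proof}
Represent each $a_i$ by a loop in the infinite cyclic cover of $E_R$. Project these loops to $E_R/\tau$, and perturb them to form an embedded link $L$. We view $E_R/\tau$ as a subset of
\[
N=(S^3\setminus\{0,\infty\})/\tau\cong \mathbb{RP}^2\times \R.
\]
Each component of $L$ lifts to a loop in the universal cover $S^3\setminus \{0,\infty\}$ of $N$, so it is null-homotopic in $N$. Hence, finitely many crossing changes turn $L$ into a link $L'$ which is an unlink contained in a ball in $N$.

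These crossing changes can be performed in thin neighborhoods of disjoint arcs with endpoints on $L$. By general position, we may take the arcs to miss the image of $R$, and then to lie in $E_R/\tau$. Then $L'$ is homotopic to $L$ in $E_R/\tau$. Lift this homotopy to $E_R$, starting from the projections of the original loops, and let $\alpha_1,\dots,\alpha_\ell$ be the resulting curves. The link in the statement is the preimage of $L'$. It consists of two unlinks in disjoint balls, so it is an unlink.
\end{proof}

By Lemma~\ref{lem:finite}, and since $A^*$ is finite, there is a $c\ge 0$ such that
\[
D^\pm(R,\chi)\ge -c\quad\text{for all }\chi\in A^*.
\]
Using Proposition~\ref{prop:seeds}, choose knots $J_1,\dots,J_\ell$ with Alexander polynomial one, in this order, such that
\begin{equation}\label{eq:growth}
\frac16\,\frd(J_i)>\frac98 b+c+2\ell+\sum_{j<i}\big(|\frd(J_j)|+|\frd(-J_j)|\big).
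\end{equation}
Let $K$ be the satellite knot of Proposition~\ref{prop:satellite}, with $\alpha'_i=\tau\alpha_i$. We glue in $-E_{J_i}$ using the gluing map of $E_{J_i}$, composed with $\tau$. Note that we may take $a_i'=sa_i$.

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The restriction of $\tau$ to the exterior of the unlink extends over the new copy of $S^3$, by interchanging $E_{J_i}$ and $-E_{J_i}$. Hence $K$ is strongly negative amphichiral. Each $J_i$ is topologically slice, by \cite[Theorem~11.7B]{FreedmanQuinn}. Satellite operations preserve topological concordance, so $K$ is topologically concordant to the slice knot $R$.

Suppose that $X$ and $F$ are as in the statement, and that $\beta=2g(F)+b_2(X)\le b$. Since $K$ is topologically slice, $\Arf(K)=0$. The module $A(K)\cong A$ has dimension $8r$, and it is annihilated by $q^2$, which has degree four. The subspace $Q$ of Theorem~\ref{thm:bound} therefore satisfies
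\[
\dim Q\ge 4r-2b>2r=\dim B.
\]
Choose $\chi\in Q\setminus B$, and put $\delta_j=\rho(\chi,a_j)-\rho(\chi,sa_j)$. By Lemma~\ref{lem:characters}, these numbers are not all zero. Let $i$ be the largest index with $\delta_i\ne 0$, and let $\varepsilon$ be the sign of $\delta_i$. We have $|\delta_i|\ge \frac16$, and $|\delta_j|\le 1$ for all $j$. Proposition~\ref{prop:satellite} and equation~\eqref{eq:growth} give
\[
D^\varepsilon(K,\chi)\ge -c-2\ell+\frac16\,\frd(J_i)-\sum_{j<i}\big(|\frd(J_j)|+|\frd(-J_j)|\big)>\frac98 b.
\]
This contradicts Theorem~\ref{thm:bound}. The claim about $g_4(K)$ is the case $X=S^4$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Using Theorem~\ref{thm:main}, choose topologically slice, strongly negative amphichiral knots $K_1,K_2,\dots$ with
\[
g_4(K_i)>i+\sum_{j<i}g_4(K_j).
\]
Each $K_i\# K_i$ is slice. By subadditivity of $g_4$, a connected sum of distinct knots in this sequence, with largest index $i$, has slice genus greater than $i$. This proves the first claim. For the second, apply Theorem~\ref{thm:main} with $X=\#^m S^2\times S^2$ and $F$ a disk.
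\end{proof}

\subsection{Further questions}

Our argument does not address the following:
\begin{enumerate}
\item Is $g_4$ unbounded on knots of finite concordance order with Alexander polynomial one? For these knots, $A(K)^*=0$.
\item Are the involutive correction terms bounded on knots of finite concordance order? If they are not, then the genus bound of \cite{JZ} would give examples without passing to covers.
\item For the knots of Theorem~\ref{thm:main}, must every normally immersed disk in $B^4$ have many double points of each sign?
\end{enumerate}

\begin{thebibliography}{HKL16}

\bibitem[BL02]{BohrLee} C.~Bohr and R.~Lee, \emph{Homology cobordism and classical knot invariants}, Comment. Math. Helv. \textbf{77} (2002), 363--382.

\bibitem[BF14]{BorodzikFriedl} M.~Borodzik and S.~Friedl, \emph{On the algebraic unknotting number}, Trans. London Math. Soc. \textbf{1} (2014), 57--84.

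\bibitem[Cha08]{Cha} J.~C. Cha, \emph{Topological minimal genus and $L^2$-signatures}, Algebr. Geom. Topol. \textbf{8} (2008), 885--909.

\bibitem[Che17]{Chen} W.~Chen, \emph{A note on 0-bipolar knots of concordance order two}, e-print, arXiv:1712.09622.

\bibitem[CHL09]{CHL} T.~D. Cochran, S.~Harvey, and C.~Leidy, \emph{Knot concordance and higher-order Blanchfield duality}, Geom. Topol. \textbf{13} (2009), 1419--1482.

\bibitem[CN20]{ConwayNagel} A.~Conway and M.~Nagel, \emph{Stably slice disks of links}, J. Topol. \textbf{13} (2020), 1261--1301.

\bibitem[DV16]{DonaldVafaee} A.~Donald and F.~Vafaee, \emph{A slicing obstruction from the $10/8$ theorem}, Proc. Amer. Math. Soc. \textbf{144} (2016), 5397--5405.

\bibitem[Don87]{Donaldson} S.~K. Donaldson, \emph{The orientation of Yang--Mills moduli spaces and 4-manifold topology}, J. Differential Geom. \textbf{26} (1987), 397--428.

\bibitem[FQ90]{FreedmanQuinn} M.~H. Freedman and F.~Quinn, \emph{Topology of 4-manifolds}, Princeton Mathematical Series, vol.~39, Princeton University Press, 1990.

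\bibitem[Fur01]{Furuta} M.~Furuta, \emph{Monopole equation and the $\frac{11}{8}$-conjecture}, Math. Res. Lett. \textbf{8} (2001), 279--291.

\bibitem[Gil82]{Gilmer} P.~M. Gilmer, \emph{On the slice genus of knots}, Invent. Math. \textbf{66} (1982), 191--197.

\bibitem[HKL16]{HKL} M.~Hedden, S.-G. Kim, and C.~Livingston, \emph{Topologically slice knots of smooth concordance order two}, J. Differential Geom. \textbf{102} (2016), 353--393.

\bibitem[Inc16]{Ince} K.~Ince, \emph{The untwisting number of a knot}, Pacific J. Math. \textbf{283} (2016), 139--156.

\bibitem[JZ20]{JZ} A.~Juh\'asz and I.~Zemke, \emph{New Heegaard Floer slice genus and clasp number bounds}, e-print, arXiv:2007.07106.

\bibitem[Kap79]{Kaplan} S.~J. Kaplan, \emph{Constructing framed 4-manifolds with given almost framed boundaries}, Trans. Amer. Math. Soc. \textbf{254} (1979), 237--263.

\bibitem[Kaw09]{Kawauchi} A.~Kawauchi, \emph{Rational-slice knots via strongly negative-amphicheiral knots}, Commun. Math. Res. \textbf{25} (2009), 177--192.

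\bibitem[KMT21]{KMT} H.~Konno, J.~Miyazawa, and M.~Taniguchi, \emph{Involutions, knots, and Floer K-theory}, e-print, arXiv:2110.09258.

\bibitem[LM85]{LivingstonMelvin} C.~Livingston and P.~Melvin, \emph{Abelian invariants of satellite knots}, Geometry and topology (College Park, Md., 1983/84), Lecture Notes in Math., vol.~1167, Springer, 1985, 217--227.

\bibitem[Man14]{Manolescu} C.~Manolescu, \emph{On the intersection forms of spin four-manifolds with boundary}, Math. Ann. \textbf{359} (2014), 695--728.

\bibitem[Mil22]{Miller} A.~N. Miller, \emph{Amphichiral knots with large 4-genus}, Bull. Lond. Math. Soc. \textbf{54} (2022), 624--634.

\bibitem[Mil68]{Milnor} J.~W. Milnor, \emph{Infinite cyclic coverings}, Conference on the Topology of Manifolds (Michigan State Univ., 1967), Prindle, Weber \& Schmidt, 1968, 115--133.

\bibitem[Yas96]{Yasuhara} A.~Yasuhara, \emph{Connecting lemmas and representing homology classes of simply connected 4-manifolds}, Tokyo J. Math. \textbf{19} (1996), 245--261.

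\end{thebibliography}

\end{document}
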